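# DOMAINS IN $\mathbb R^3$ WHICH ARE QUASICONFORMALLY EQUIVALENT TO A BALL

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We characterize, by their quasihyperbolic geometry, the domains in $\mathbb R^3$ which can be mapped quasiconformally onto a ball. Nothing is assumed about the boundary. If the area of the boundary grows at most quadratically, the criterion is that the complement is connected and the quasihyperbolic metric is Gromov hyperbolic and uniformly simply connected. For $n\ge3$, $n\neq4$, we show that a domain in $\mathbb R^n$ is quasiconformally equivalent to a ball exactly when it is uniformly simply connected and quasi-isometric to hyperbolic $n$-space. As an application, we obtain a converse to a theorem of Huang and Wang on John domains.

## 1. INTRODUCTION AND THE MAIN RESULTS

Throughout, $n\ge3$ and $D\ne\mathbb R^n$ is a domain in $\mathbb R^n$. We write $d(z)=\operatorname{dist}(z,\partial D)$. The *quasihyperbolic metric* $k=k_D$ has length element $|dz|/d(z)$. Its balls are denoted by $B_k(x,r)$, and "geodesic" refers to this metric.

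**Definition 1.1.** $D$ is *$\delta$-hyperbolic*, or *Gromov hyperbolic*, if each side of every geodesic triangle lies within distance $\delta$ of the other two. $D$ is *$\psi$-uniformly simply connected* if, for all $x\in D$ and $r>0$, every loop in $B_k(x,r)$ is null-homotopic in $B_k(x,\psi(r))$.

In the plane, the Riemann mapping theorem identifies the quasiconformal images of the disk. The corresponding problem in space goes back at least to Gehring and Väisälä [16].

**Problem 1.2.** Characterize geometrically the domains which are quasiconformally equivalent to the unit ball $\mathbb B^n$.

It is shown in [16] that a slab, and a domain with an inward spire, are not of this kind. Gehring [14] reduced the problem to the existence of a quasiconformal mapping near the boundary. For cylinders the answer is known.

**Theorem A.** ([26]) *Let $G\neq\mathbb R^2$ be a simply connected plane domain. Then $G\times\mathbb R$ is quasiconformally equivalent to $\mathbb B^3$ if and only if $G$ satisfies the internal chord-arc condition.*

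For general domains, much work has gone into necessary conditions, such as Gromov hyperbolicity, the separation property and the Gehring–Hayman inequality; see [3, 5, 17]. One such result concerns John domains. Let $\ell$ denote Euclidean length and $\lambda_D$ the inner length metric. Recall that $D$ is a *John domain* if, for some $c$, any $z_1,z_2\in D$ are joined by a *cone arc* $\gamma$, that is, $\min_j\ell(\gamma[z_j,z])\le c\,d(z)$ for $z\in\gamma$. It is *inner uniform* if one can also require $\ell(\gamma)\le c\,\lambda_D(z_1,z_2)$. Answering a question of Heinonen [18], Huang and Wang proved the following.

**Theorem B.** ([20]) *If a John domain is quasiconformally equivalent to a ball, then its geodesics are cone arcs with a uniform constant, and the domain is inner uniform.*

Our aim is to solve Problem 1.2 in $\mathbb R^3$. We need a form of the combinatorial modulus condition of Cannon and of Bonk and Kleiner (see [6]), stated inside the domain.

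**Definition 1.3.** Fix $o\in D$ and, for each $R>0$, a maximal $1$-separated subset $V_R$ of the sphere $\{k(o,\cdot)=R\}$, in the metric $k$. For $x\in D$ and $L\ge1$, an *$(x,L)$-chain* is a sequence $v_0,\dots,v_m$ in $V_R$ such that $k(v_{i-1},v_i)\le L$ and some geodesic from $v_0$ to $v_m$ passes within distance $L$ of $x$. We say that $D$ satisfies the *length–area condition* if there is a function $M$ with the following property. Whenever $R\ge k(o,x)+2L$, there is $\rho:V_R\to[0,\infty)$ with

$$\sum_{i=0}^m\rho(v_i)\ge1\ \text{ for every $(x,L)$-chain},\qquad \sum_{v\in V_R}\rho(v)^2\le M(L).$$

The main results are proved in Sections 4 and 5.

**Theorem 1.4.** *A domain $D\subsetneq\mathbb R^3$ is quasiconformally equivalent to $\mathbb B^3$ if and only if*

1. *$(\mathbb R^3\cup\{\infty\})\setminus D$ is connected;*
2. *$D$ is uniformly simply connected;*
3. *$D$ is Gromov hyperbolic; and*
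4. *$D$ satisfies the length–area condition.*

*The dilatation and the data $\psi,\delta,M$ depend only on each other.*

**Theorem 1.5.** *Suppose that $D\subsetneq\mathbb R^3$ and that*

$$\mathcal H^2(\partial D\cap B(y,r))\le Ar^2\qquad(y\in\mathbb R^3,\ r>0).\tag{$*$}$$

*Then $D$ is quasiconformally equivalent to $\mathbb B^3$ if and only if (1), (2) and (3) hold. The dilatation can be bounded in terms of $\psi$, $\delta$ and $A$.*

**Remark 1.6.** (i) The domain need not be uniform or John, and $\partial D$ need not be a surface.

(ii) The complement of a point, the complement of a ray and a slab all satisfy $(*)$. Among the first three conditions they violate only (1), (2) and (3), respectively. If $G$ is bounded by a snowflake quasiline, then $G\times\mathbb R$ satisfies (1)–(3). By Theorem A, condition (4) therefore cannot be omitted from Theorem 1.4.

The mappings come from the next theorem, which is proved in Section 3. Here $\mathbb H^n$ is the upper half-space with its hyperbolic metric $k_{\mathbb H}$.

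**Theorem 1.7.** *Let $n\ne4$. A domain $D\subsetneq\mathbb R^n$ is quasiconformally equivalent to $\mathbb B^n$ if and only if it is uniformly simply connected and $(D,k)$ is quasi-isometric to $\mathbb H^n$. In that case every quasi-isometry $\mathbb H^n\to(D,k)$ lies at bounded distance from a bilipschitz homeomorphism, quantitatively.*

**Remark 1.8.** Homotopy conditions akin to (2) were introduced by Alestalo [1] and by Heinonen and Yang [19]. Using surgery, Attie [2] obtained a rigidity theorem for uniformly contractible manifolds of bounded geometry modelled on Euclidean $n$-space, $n\ge5$. We make no claim for $n=4$. For $n\ge5$ the quasi-isometry remains a hypothesis.

As an application we get a converse to Theorem B.

**Corollary 1.9.** *A John domain in $\mathbb R^3$ satisfying $(*)$ is quasiconformally equivalent to $\mathbb B^3$ if and only if it is inner uniform and satisfies (1) and (2).*

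## 2. PRELIMINARIES

The letters $C,c$ denote positive constants which depend only on the data at hand and may change from line to line. Euclidean balls are written $B(x,r)$, and $\lambda_D$-balls $B_\lambda(x,r)$. We identify $\mathbb R^n\cup\{\infty\}$ with the unit sphere $\mathbb S^n$, carrying the chordal metric.

The space $(D,k)$ is proper and geodesic [15]. If an arc $\gamma$ from $x$ to $y$ has quasihyperbolic length at most $r$, then

$$\ell(\gamma)\le(e^r-1)d(x),\qquad e^{-r}\le d(y)/d(x)\le e^r.\tag{2.1}$$

Comparison of volumes then shows that

$$\text{a $1$-separated subset of $B_k(x,r)$ has at most $C(n,r)$ points.}\tag{2.2}$$

We call $D$ *uniformly contractible* if, for some function $\psi'$, every $B_k(x,r)$ is contractible in $B_k(x,\psi'(r))$.

A map $\varphi$ between metric spaces is a *$\mu$-quasi-isometry* if its image is $\mu$-dense and it takes pairs at distance $s$ to pairs at distance between $s/\mu-\mu$ and $\mu s+\mu$. Quasiconformal mappings are quasi-isometries in the quasihyperbolic metrics, quantitatively [15, Theorem 3]. A homeomorphism which is bilipschitz in these metrics has bounded linear dilatation, and so is quasiconformal.

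If $D$ is $\delta$-hyperbolic, $Z$ denotes its Gromov boundary, $\widehat D=D\cup Z$ its compactification, and $(\cdot|\cdot)$ the Gromov product at $o$. We give $Z$ a visual metric $d_Z(\xi,\eta)\asymp e^{-\kappa(\xi|\eta)}$, where $\kappa=\kappa(\delta)$. Elementary facts about hyperbolic spaces, including the stability of quasigeodesics, can be found in [9, III.H].

**Theorem C.** ([5, Section 7], [3, Theorem 0.1]) *Let $D$ be $\delta$-hyperbolic. There is $C_0=C_0(n,\delta)\ge1$ such that, for every geodesic $\gamma$ and every path $\alpha$ in $D$ with the same end points, $\ell(\gamma)\le C_0\ell(\alpha)$ and $\alpha$ meets $B(z,C_0d(z))$ for each $z\in\gamma$.*

**Theorem D.** ([7, Theorems 7.4, 8.2, 9.2], with (2.2)) *Let $D$ be $\delta$-hyperbolic. Then $Z$ is doubling. If every point of $D$ lies within distance $C$ of a geodesic ray from $o$, $\operatorname{diam}Z\ge1/C$, and $Z$ is quasisymmetric to $\mathbb S^{n-1}$, then $(D,k)$ is quasi-isometric to $\mathbb H^n$, quantitatively.*

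A metric space is *linearly locally connected* if there is $\Lambda$ such that any two points in a ball $B(a,r)$ are joined by a continuum in $B(a,\Lambda r)$, and any two points outside $B(a,r)$ are joined by a continuum outside $B(a,r/\Lambda)$. The following is a special case of the Bonk–Kleiner criterion.

**Theorem E.** ([6, Theorem 11.1]) *Let $Z$ be a doubling, linearly locally connected metric space homeomorphic to $\mathbb S^2$. Let $N_\tau$ be a maximal $\tau$-separated subset, two of whose points are adjacent if their $2\tau$-balls meet. Suppose there is $M_0$ such that, for all $a\in Z$, $r>0$ and $\tau\le r/M_0$, some $w:N_\tau\to[0,\infty)$ satisfies $\sum w^2\le M_0$ and has sum at least $1$ along every chain of adjacent points from $B(a,2r)$ to $Z\setminus B(a,3r)$. Then $Z$ is quasisymmetric to $\mathbb S^2$, quantitatively.*

We also need several results from geometric topology.

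**Theorem F.** ([11] for $n\ge5$, [21] for $n=3$) *For each $\varepsilon>0$ there is $\eta>0$ with the following property. Let $X$ be homeomorphic to $\mathbb S^n$, and let $f:X\to\mathbb S^n$ and $g:\mathbb S^n\to X$ be continuous. Suppose that $fg\simeq\mathrm{id}$ by a homotopy whose tracks have diameter less than $\eta$, and $gf\simeq\mathrm{id}$ by a homotopy whose tracks have $f$-images of diameter less than $\eta$. Then $f$ is $\varepsilon$-close to a homeomorphism.*

**Theorem G.** (A consequence of [13, Theorem 5.1]) *Let $O\subset\mathbb R^n$ be open, $K\subset O$ compact and $\varepsilon>0$. Every embedding $O\to\mathbb R^n$ sufficiently close to the inclusion, in the uniform norm, agrees on $K$ with a homeomorphism of $\mathbb R^n$ which is $\varepsilon$-close to the identity.*

**Theorem H.** ([24, Section 7]) *Let $n\ne4$, and let $h$ be a homeomorphism between proper subdomains of $\mathbb R^n$. Suppose that $h$ and $h^{-1}$ have modulus of continuity $\omega$ in the quasihyperbolic metrics. Then, in these metrics, $h$ lies within distance $1$ of a $C(n,\omega)$-bilipschitz homeomorphism.*

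**Theorem I.** *Let $X$ be a finite-dimensional compact metrizable space, and let $Z\neq\emptyset$ be a closed nowhere dense subset such that $X\setminus Z$ is a $3$-manifold without boundary.*

(a) ([4, Proposition 2.1]) *Suppose that, for every $m\ge0$, each neighborhood $U$ of a point of $Z$ contains a neighborhood $V$ of that point such that all maps $\mathbb S^m\to V\setminus Z$ are null-homotopic in $U\setminus Z$. Then $X$ is an ANR, and there is a homotopy $\Phi_t:X\to X$ with $\Phi_0=\mathrm{id}$ and $\Phi_t(X)\cap Z=\emptyset$ for $t>0$.*

(b) ([22], [8, Theorem V.16.32]) *If $X$ is an ANR and $H_*(X,X\setminus\{\xi\})=0$ for all $\xi\in Z$, then $Z$ is a homology $2$-manifold without boundary, and hence a closed surface.*

## 3. THE PROOF OF THEOREM 1.7

**3.1. Uniform contractibility.** Let $\varphi:\mathbb H^n\to D$ be a $\mu$-quasi-isometry. Take a locally finite partition of unity $\{\chi_i\}$ on $D$ with supports of $k$-diameter at most $1$. Choose $w_i\in\mathbb H^n$ with $\varphi(w_i)$ within distance $\mu$ of $\operatorname{supp}\chi_i$. Since hyperbolic balls are convex in the Euclidean sense, $p=\sum\chi_iw_i$ is a continuous quasi-isometry $D\to\mathbb H^n$, and

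$$k(\varphi(p(y)),y)\le C.\tag{3.1}$$

**Lemma 3.2.** *If $(D,k)$ is quasi-isometric to $\mathbb H^n$, then $H_i(D;\mathbb Z)=0$ for all $i\ge1$.*

**Proof.** For fixed $r$, the chordal diameter of $B_k(y,r)$ tends to $0$ as $y$ leaves the compact subsets of $D$. Near finite boundary points this follows from (2.1). Near $\infty$ it follows from $k(y,z)\ge\big|\log(|y-b|/|z-b|)\big|$, where $b\in\partial D$.

Average the values of $\varphi$ in $\mathbb R^{n+1}\supset\mathbb S^n$, using a partition of unity on $\mathbb H^n$ with supports of diameter at most $1$. This gives a continuous $q_0:\mathbb H^n\to\mathbb R^{n+1}$. By the first paragraph and (3.1), $|q_0(w)-\varphi(w)|\to0$ and $|q_0p(y)-y|\to0$ as $w$ and $y$ leave compact sets.

Let $K\subset D$ be a compact polyhedron. For a large closed ball $B\subset\mathbb H^n$, the map $q_1=q_0/|q_0|$ sends $\mathbb H^n\setminus B$ into $\mathbb S^n\setminus K$. For a large compact polyhedron $K'$ with $K\subset K'\subset D$, the map $p$ sends $D\setminus K'$ into $\mathbb H^n\setminus B$, and the inclusion $D\setminus K'\to\mathbb S^n\setminus K$ is homotopic to $q_1p$ along short spherical arcs. Since $\mathbb H^n\setminus B\simeq\mathbb S^{n-1}$, this inclusion vanishes on $\widetilde H_j$ for $0\le j\le n-2$, over any field.

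By the Mayer–Vietoris sequence of $\mathbb S^n=D\cup(\mathbb S^n\setminus K')$, the map $\widetilde H_j(D\setminus K')\to\widetilde H_j(\mathbb S^n\setminus K')$ is onto. Hence $\widetilde H_j(\mathbb S^n\setminus K')\to\widetilde H_j(\mathbb S^n\setminus K)$ is zero. By Alexander duality, $H_i(K)\to H_i(K')$ is zero for $1\le i\le n-1$.

Thus $H_i(D)=0$ for these $i$, and also for $i\ge n$, because $D$ is an open $n$-manifold. As this holds over every field, it holds over $\mathbb Z$. □

**Lemma 3.3.** *Let $D$ be $\psi$-uniformly simply connected. Suppose that either*

(a) *there is a $\mu$-quasi-isometry $\mathbb H^n\to D$, or*

(b) *$n=3$ and $\mathbb S^3\setminus D$ is connected.*

*Then $D$ is uniformly contractible, with $\psi'$ depending only on the data.*

**Proof.** Otherwise there are $r>0$ and domains $D_j$ with the same data, normalized by $0\in D_j$ and $\operatorname{dist}(0,\partial D_j)=1$, such that $B_{k_j}(0,r)$ is not contractible in $B_{k_j}(0,j)$. Here $k_j=k_{D_j}$.

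We may assume that $\mathbb S^n\setminus D_j$ converges to a compact set $E$ in the Hausdorff metric. Let $D$ now be the component of $\mathbb S^n\setminus E$ containing $0$. The distances to $\partial D_j$ converge to $d$ uniformly on each compact ball $\overline B_k(0,t)$. Hence $k_j\to k$ locally uniformly, and for each $t$ and all large $j$,

$$B_{k_j}(0,t)\subset B_k(0,t+1)\subset B_{k_j}(0,t+2).\tag{3.4}$$

It follows from (3.4) and the hypothesis that $D$ is simply connected.

In case (a), precompose the quasi-isometries $\varphi_j$ with isometries so that $k_j(\varphi_j(e_n),0)\le\mu$, where $e_n=(0,\dots,0,1)$. Their pointwise limit along a free ultrafilter is a $2\mu$-quasi-isometry $\mathbb H^n\to D$. So $D$ is acyclic by Lemma 3.2. In case (b), $E$ is connected, so $H_2(D)=0$ by Alexander duality.

In both cases $D$ is contractible, by the theorems of Hurewicz and Whitehead. Thus $\overline B_k(0,r+1)$ contracts inside a compact subset of $D$. By (3.4) this contradicts the choice of $D_j$. □

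**3.2. Determination of local models.** Fix $n\ne4$, $\mu$ and $\psi$. Let $\mathcal C$ be the class of all pairs $(D,\varphi)$ in which $D$ is $\psi$-uniformly simply connected and $\varphi:\mathbb H^n\to D$ is a $\mu$-quasi-isometry. We treat all these pairs simultaneously.

Triangulate $\mathbb H^n$ and $D$ by simplices of diameter at most $1$. By Lemma 3.3, the values of $\varphi$ at the vertices extend, skeleton by skeleton, to a continuous $q:\mathbb H^n\to D$ with $k(q,\varphi)\le C$. In the same way we get a homotopy $qp\simeq\mathrm{id}$ with tracks of diameter at most $C$. Hyperbolic segments give such a homotopy $pq\simeq\mathrm{id}$.

So $p$ is a proper homotopy equivalence, and $D$ is contractible and simply connected at infinity. Therefore $D$ is homeomorphic to $\mathbb R^n$, by [12] for $n=3$ and [23] for $n\ge5$.

Let $\mathcal G$ be the set of isometries $g(w)=2^m(w+(z,0))$ of $\mathbb H^n$, where $m\in\mathbb Z$ and $z\in\mathbb Z^{n-1}$. The set $\mathcal Ge_n$ is $C$-dense. Partition $D$ into half-open dyadic Whitney cubes, and choose a map

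$$p_0:D\to\mathcal Ge_n,\qquad k_{\mathbb H}(p_0,p)\le C,$$

which is constant on each cube.

For positive integers $N,U$, define a homeomorphism $\mathbb H^n\to\mathbb R^n$ by

$$\Theta_{N,U}(x,t)=\big(x/U,\ N^{-1}\log_2t\big).$$

We write $I(a)=(-a,a)^n$, and $\|\cdot\|$ for the maximum norm.

**Lemma 3.5.** *For every $\theta>0$ there are $N$ and $U_0$ with the following property. Let $U\ge U_0$, $g\in\mathcal G$, $\Theta=\Theta_{N,U}\,g^{-1}$ and $(D,\varphi)\in\mathcal C$. Then there is a homeomorphism $F:D\to\mathbb R^n$ such that $\|F(y)-\Theta p_0(y)\|<\theta$ whenever one of these two points lies in $I(2)$.*

**Proof.** Let $\varepsilon>0$, and take $\eta\le\varepsilon$ from Theorem F. Consider a set of hyperbolic diameter at most $C$. If it meets $\{|\log_2t|\le10N/\eta\}$, its image under $\Theta_{N,U}$ has Euclidean diameter at most

$$C'\big(N^{-1}+2^{10N/\eta}U^{-1}\big).$$

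Otherwise the image lies outside $B(0,10/\eta)$. Choosing first $N$ and then $U_0$ large, we make its chordal diameter less than $\eta$ in both cases.

The maps $\Theta p$ and $q\Theta^{-1}$, and the homotopies above, are proper. Their extensions to the one-point compactifications therefore satisfy the hypotheses of Theorem F. Compose the resulting homeomorphism with a small rotation so that it preserves $\infty$. We obtain a homeomorphism $F:D\to\mathbb R^n$ within chordal distance $3\varepsilon$ of $\Theta p_0$. For small $\varepsilon$ this is the assertion. □

**3.3. Gluing the models.** Lemma 3.5 gives no modulus of continuity. We shall obtain one by using only finitely many models. This device is due to Carleson [10] and to Tukia and Väisälä [25].

Put $U(m)=U_0$ for even $m$, and $U(m)=2^NU_0$ for odd $m$. For $\nu=(z,m)\in\mathbb Z^{n-1}\times\mathbb Z$, let

$$g_\nu(w)=2^{mN}\big(w+(U(m)z,0)\big),\qquad\Theta_\nu=\Theta_{N,U(m)}\,g_\nu^{-1},\qquad P_\nu(a)=\Theta_\nu^{-1}(I(a)).$$

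With $s(x,t)=N^{-1}\log_2t$, this means that

$$\Theta_\nu(x,t)=\Big(\frac{x}{2^{mN}U(m)}-z,\ s(x,t)-m\Big).$$

The distance $|w-w'|_m=\|\Theta_\nu w-\Theta_\nu w'\|$ does not depend on $z$. The choice of $U(m)$ gives

$$|w-w'|_m\le|w-w'|_{m\pm1}\qquad\text{for odd }m.\tag{3.6}$$

Call the class of $\nu$ modulo $2$ its *color*. Number the colors $1,\dots,2^n$ so that those with even $m$ come first. The boxes $P_\nu(1)$ of one color are disjoint. Fix $\frac34=a_0>a_1>\dots>a_{2^n}>\frac12$, and put

$$A_j=\bigcup_{\operatorname{color}(\nu)\le j}P_\nu(a_j),\qquad A_j'=\bigcup_{\operatorname{color}(\nu)<j}P_\nu(a_j).$$

Then $A_0=\emptyset$, $A_j'\subset A_{j-1}$ and $A_{2^n}=\mathbb H^n$. For $\nu=(z,m)$ of color $j$, let

$$O_j=\Theta_\nu(A_{j-1})\cap I(1),\qquad K_j=\overline{\Theta_\nu(A_j')\cap I(7/8)}\subset O_j.$$

These sets do not depend on $\nu$, $N$ or $U_0$. Indeed, $\Theta_\nu$ takes the boxes of level $m$ to integer translates of a cube. Boxes of levels $m\pm1$ occur only when $m$ is odd. In that case all of them occur, and their images fill two horizontal slabs. Other levels contribute nothing.

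Set $\varepsilon_{2^n}=1/16$. Going downwards, use Theorem G to choose $\varepsilon_{j-1}\le\varepsilon_j/2$ so that every embedding of $O_j$ which is $2\varepsilon_{j-1}$-close to the inclusion agrees on $K_j$ with a homeomorphism of $\mathbb R^n$ which is $\varepsilon_j/2$-close to the identity. Only now do we fix $N$ and $U_0$, by Lemma 3.5 with $\theta=\varepsilon_0$.

For $g\in\mathcal G$, let $\sigma_g$ be the map $y\mapsto2^i(y+b)$ which takes $[0,1)^n$ onto the Whitney cube containing $\varphi(ge_n)$. All these maps are dyadic. Hence (2.1) shows, uniformly over $\mathcal C$, that

$$\text{if } k_{\mathbb H}(ge_n,g'e_n)\le r,\text{ then $g^{-1}g'$ and $\sigma_g^{-1}\sigma_{g'}$ lie in finite sets determined by $r$.}\tag{3.7}$$

**Lemma 3.8.** *For $0\le j\le2^n$ and $(D,\varphi)\in\mathcal C$, there are embeddings $h_j:A_j\to D$ with the following properties.*

(a) *$|p_0h_j(w)-w|_m<\varepsilon_j$ whenever $w\in A_j$, $|s(w)-m|\le1$, and $m$ has the parity belonging to color $j$.*

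(b) *For each $r$, the maps $\sigma_g^{-1}h_jg$, restricted to $g^{-1}(A_j)\cap\overline B_{k_{\mathbb H}}(e_n,r)$, form a finite set as $g\in\mathcal G$ and $(D,\varphi)\in\mathcal C$ vary.*

**Proof.** The case $j=0$ is empty. Suppose that $h_{j-1}$ is given. It satisfies (a) also for the parity of color $j$: at the one step where the parity changes, this follows from (3.6).

For each $\nu$ of color $j$, we look for an embedding $f_\nu:I(7/8)\to D$ such that

$$\|\Theta_\nu p_0f_\nu-\mathrm{id}\|<\varepsilon_j,\qquad f_\nu=h_{j-1}\Theta_\nu^{-1}\ \text{ on }K_j\cap I(7/8).\tag{3.9}$$

To see that one exists, take $F$ from Lemma 3.5 for $\Theta_\nu$. The embedding $Fh_{j-1}\Theta_\nu^{-1}$ of $O_j$ is $2\varepsilon_{j-1}$-close to the inclusion. So it agrees on $K_j$ with a homeomorphism $G$ which is $\varepsilon_j/2$-close to the identity. Then $F^{-1}G$ solves (3.9).

Put $\sigma=\sigma_{g_\nu}$. As a problem for $\sigma^{-1}f_\nu$, (3.9) is determined by two objects:

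- the map $\sigma^{-1}h_{j-1}\Theta_\nu^{-1}$ on $O_j$;
- the map $\Theta_\nu p_0\sigma$, restricted to the set where its value lies in $I(2)$.

The first has finitely many possibilities by (b). The domain of the second is the $\sigma$-preimage of a union of Whitney cubes at bounded $k$-distance from $\varphi(g_\nu e_n)$. By (2.1), only finitely many dyadic cubes occur among these preimages. On each of them the map is constant, with finitely many possible values by (3.7).

Thus only finitely many problems arise. We choose one solution for each, and use it whenever that problem occurs. Define

$$h_j=h_{j-1}\ \text{ on }A_j',\qquad h_j=f_\nu\Theta_\nu\ \text{ on }P_\nu(a_j)\ \text{ for $\nu$ of color }j.$$

By (3.9), $h_j$ is well defined and continuous, satisfies (a), and equals $f_\nu\Theta_\nu$ on all of $A_j\cap P_\nu(7/8)$.

Suppose that $h_j(w)=h_j(w')$. If both points lie in $A_j'$, then $w=w'$. Otherwise we may assume that $w\in P_\nu(a_j)$ with $\nu=(z,m)$ of color $j$. The last coordinates in (a) give $|s(w)-s(w')|<1/8$, so (a) applies to $w'$ with this same $m$. Hence $|w-w'|_m<1/8$ and $w'\in P_\nu(7/8)$. Since $f_\nu$ is injective, $w=w'$. By invariance of domain, $h_j$ is an embedding.

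Finally, a ball of radius $r$ about $ge_n$ meets boundedly many boxes $P_\nu(1)$. For each of them, $g^{-1}g_\nu$, $\sigma_g^{-1}\sigma_{g_\nu}$, the color and the chosen solution range over finite sets. Together with (b) for $h_{j-1}$, this proves (b) for $h_j$. □

**3.4. The proof of Theorem 1.7.** The ball is Möbius equivalent to $\mathbb H^n$. A quasiconformal mapping $\mathbb H^n\to D$ is both a homeomorphism and a quasi-isometry. So the conditions are necessary.

Conversely, let $(D,\varphi)\in\mathcal C$ and $h=h_{2^n}$. By Lemma 3.8(a), $k_{\mathbb H}(p_0h,\mathrm{id})\le C$, and so $k(h,\varphi)\le C$ by (3.1). Thus $h$ is a proper open embedding of $\mathbb H^n$ into $D$, and therefore a homeomorphism. Moreover, $k(h(w),h(w'))\le1$ implies $k_{\mathbb H}(w,w')\le C$.

Any two points at distance at most $C$ lie in a closed ball of fixed radius $r$ about some $ge_n$. On this ball, $d\circ h$ is comparable to the scale factor of $\sigma_g$. By Lemma 3.8(b), $\sigma_g^{-1}hg$ is one of finitely many embeddings of the compact ball $\overline B_{k_{\mathbb H}}(e_n,r)$. These embeddings and their inverses have a common Euclidean modulus of continuity.

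Now $k(y,y')$ and $|y-y'|/d(y)$ are comparable when either is small. Hence $h$ and $h^{-1}$ have a quasihyperbolic modulus of continuity depending only on $n,\mu,\psi$. Theorem H completes the proof. □

## 4. THE PROOF OF THEOREM 1.4

In 4.1 and 4.2 we assume that $D\subset\mathbb R^3$ satisfies (1)–(3). By Lemma 3.3, $D$ is uniformly contractible, and in particular contractible. The constants depend only on $\psi$ and $\delta$.

**4.1. Elementary properties.**

**Lemma 4.1.** *Let $a\in D$. Every map $\alpha:\mathbb S^m\to D$ is null-homotopic in the $C(m)$-neighborhood of the union of the geodesics from $a$ to the points of $\alpha(\mathbb S^m)$. A loop through $a$ of Euclidean length $l$ is null-homotopic in $B_\lambda(a,Cl)$.*

**Proof.** Triangulate $\mathbb S^m$ so that the images of the simplices have $k$-diameter at most $1$. For each vertex $v$, let $\gamma_v$ be a unit speed geodesic from $a$ to $\alpha(v)$, kept constant after it arrives. For adjacent vertices, hyperbolicity gives $k(\gamma_v(t),\gamma_{v'}(t))\le C$.

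Let $T$ be an integer exceeding all the lengths. Prescribe the values $a$ on $\mathbb S^m\times\{0\}$, $\alpha$ on $\mathbb S^m\times\{T\}$, and $\gamma_v$ on $\{v\}\times[0,T]$. Subdivide $[0,T]$ at the integers. Uniform contractibility extends this map over the product cells, in order of dimension, with images of bounded diameter. This proves the first assertion.

The second is clear if $l<d(a)$. Otherwise, by Theorem C, the geodesics from $a$ to the loop have length at most $C_0l$, and $d\le(C_0+1)l$ on them. Now use the first assertion and (2.1). □

**Lemma 4.2.** *For each $v\in D$ there is $v^*\in D$ with $k(v,v^*)\le C$ such that every geodesic from $o$ to a point of*

$$G_v=B_\lambda(v^*,4d(v^*))$$

*passes within $k$-distance $C$ of $v$. Moreover, $v$ lies within distance $C$ of a geodesic ray from $o$, and $\operatorname{diam}Z\ge c$.*

**Proof.** Assume that $d(v)=1$, and let $b$ be a nearest boundary point. Put $\theta^{-1}=10e^{2\delta}(4C_0+1)$. Let $v_1$ be the point of the segment from $v$ to $b$ with $d(v_1)=\theta$.

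By (1), the sphere $\partial B(b,1/2)$ contains a point outside $D$. Move towards it along a great circle, starting from the midpoint of the segment, and let $v_2$ be the first point with $d(v_2)=\theta$. Then $|v_1-v_2|>1/4$ and $k(v,v_i)\le3/\theta$. Fix a point $w$ on a geodesic from $v_1$ to $v_2$ which lies outside both balls $\overline B(v_i,1/10)$. Then $k(v,w)\le9/\theta$.

Let $y_i\in B_\lambda(v_i,4\theta)$. By Theorem C and (2.1), the $2\delta$-neighborhood of a geodesic from $v_i$ to $y_i$ lies in $B(v_i,1/10)$. Geodesic quadrilaterals are $2\delta$-thin, so $w$ is within $2\delta$ of any geodesic from $y_1$ to $y_2$. Hence, given geodesics from $o$ to $y_1$ and to $y_2$, one of them passes within $3\delta$ of $w$. As the $y_i$ and the geodesics were arbitrary, one of $v_1,v_2$ can serve as $v^*$.

The set $G_v$ contains a sequence tending to $\partial D$. Geodesics from $o$ to its points subconverge to the required ray. Finally, take $v=o$ and let $y_1,y_2$ tend to $\partial D$. We obtain two points of $Z$ whose Gromov product is at most $C$. □

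**4.2. The Gromov boundary.** The first half of the next proof follows the treatment of $3$-manifold groups by Bestvina and Mess [4].

**Lemma 4.3.** *$Z$ is homeomorphic to $\mathbb S^2$ and is linearly locally connected, quantitatively.*

**Proof.** Since $Z$ is doubling, $\widehat D$ is finite-dimensional. The sets $\{(\cdot|\xi)>T\}$ form a neighborhood basis at $\xi\in Z$. If $(\cdot|\xi)>T$ at both ends of a geodesic, then $(\cdot|\xi)>T-C$ along it. So Lemma 4.1, with $a$ in the image of the sphere, verifies the hypothesis of Theorem I(a).

Let $\Phi_t$ be the homotopy provided there. It shows that $\widehat D$ and each $\widehat D\setminus\{\xi\}$, $\xi\in Z$, are homotopy equivalent to $D$, and hence contractible. By Theorem I(b), $Z$ is a closed surface. From now on we use coefficients in $\mathbb Z/2$. We have

$$\widetilde H^i(Z)\cong H^{i+1}(\widehat D,Z)\cong H_c^{i+1}(D)\cong H_{2-i}(D),$$

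so $Z$ is a sphere.

For $y\in D$, the map $H^3(\widehat D,\widehat D\setminus\{y\})\to H^3(\widehat D,Z)\cong H^3_c(D)$ is an isomorphism. Hence so is $H^2(\widehat D\setminus\{y\})\to H^2(Z)$, and

$$Z\text{ does not bound in }\widehat D\setminus\{y\}.\tag{4.4}$$

**Claim 4.5.** *Let a Jordan curve $J\subset Z$ separate $\xi$ from $\eta$ in $Z$. Let $\beta$ be a path from $\xi$ to $\eta$ with interior in $D$. Then $J$ is not null-homotopic in $\widehat D\setminus\beta$.*

Suppose that $J$ bounds a singular disk $\Delta$ missing $\beta$. Let $Z_\xi\ni\xi$ and $Z_\eta\ni\eta$ be the closed disks in $Z$ bounded by $J$. The cycle $\Delta+Z_\eta$ bounds in the contractible space $\widehat D\setminus\{\xi\}$. By compactness it bounds in $\widehat D\setminus\{y\}$ for $y\in\beta$ near $\xi$.

For $y\in D$ off the cycle this property is locally constant, since $y$ can be moved by a homeomorphism supported in a small ball. So it holds at all interior points $y$ of $\beta$. The same is true of $\Delta+Z_\xi$. Adding the two cycles contradicts (4.4), and Claim 4.5 follows.

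Recall that two points in different components of a compact subset of $\mathbb S^2$ are separated by a Jordan curve which misses that subset. Let $a\in Z$, and write $r=e^{-\kappa T}$ and $\Lambda=e^{\kappa S}$.

Suppose first that $\xi,\eta\in B_Z(a,r)$ lie in different components of $\overline B_Z(a,\Lambda r)$. Take a separating curve $J$ outside this ball. Push $J$ slightly into $D$ by $\Phi_t$, and contract it by Lemma 4.1 with vertex $o$. Throughout this contraction $(\cdot|a)\le T-S+C$. On a geodesic line from $\xi$ to $\eta$ we have $(\cdot|a)\ge T-C$. For $S>2C$ this contradicts Claim 4.5.

Suppose next that $\xi,\eta\notin B_Z(a,r)$ lie in different components of $Z\setminus B_Z(a,r/\Lambda)$. Take a separating curve $J\subset B_Z(a,r/\Lambda)$. Push it slightly into $D$, and contract it with vertex on the pushed curve. Now $(\cdot|a)\ge T+S-C$ throughout the contraction, whereas $(\cdot|a)\le T+C$ on rays from $o$ to $\xi$ and to $\eta$. For $S>2C$ this again contradicts Claim 4.5. □

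**4.3. The proof of Theorem 1.4.** *Sufficiency.* We verify the hypothesis of Theorem E. Let $a\in Z$ and $\tau\le r/M_0$, where $M_0$ is large. We may assume that $r\le\operatorname{diam}Z$. Put

$$T=\max\{0,-\kappa^{-1}\log r\},\qquad R=-\kappa^{-1}\log\tau.$$

Let $x$ be the point at distance $T$ from $o$ on a ray to $a$. For $\zeta\in N_\tau$, choose $v(\zeta)\in V_R$ within distance $1$ of the point at distance $R$ on a ray from $o$ to $\zeta$.

Adjacent points of $N_\tau$ have Gromov product at least $R-C$, so their images under $v$ are at distance at most $C$. If $v(\zeta)=v(\zeta')$, then $d_Z(\zeta,\zeta')\le C\tau$. Since $Z$ is doubling, $v$ is at most $C$-to-one.

Consider a chain starting at $\zeta\in B_Z(a,2r)$, and stop it at its first point $\zeta'$ outside $B_Z(a,3r)$. Then $r\le d_Z(\zeta,\zeta')\le6r$. Hence $|(\zeta|\zeta')-T|\le C$ and $(\zeta|a)\ge T-C$. It follows that a geodesic from $v(\zeta)$ to $v(\zeta')$ passes within distance $C$ of $x$.

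The image of the stopped chain is therefore an $(x,L)$-chain with $L=L(\delta)$. If $M_0$ is large, then $R\ge T+2L$. With $\rho$ from Definition 1.3, the weight $w=\rho\circ v$ has sum at least $1$ along the chain, and $\sum w^2\le CM(L)$.

By Lemma 4.3 and Theorem E, $Z$ is quasisymmetric to $\mathbb S^2$. By Lemma 4.2 and Theorem D, $(D,k)$ is quasi-isometric to $\mathbb H^3$. Theorem 1.7 now gives the quasiconformal mapping.

*Necessity.* Let $f:D\to\mathbb B^3$ be $K$-quasiconformal; the constants now depend on $K$ and $L$. Condition (1) follows from Alexander duality. Conditions (2) and (3) hold because $f$ is a homeomorphism and a quasi-isometry onto the hyperbolic ball.

To prove (4), compose $f$ with a Möbius transformation so that $f(x)=0$, and put $r(v)=1-|f(v)|$. Let $v_0,\dots,v_m$ be an $(x,L)$-chain. By the stability of quasigeodesics, the hyperbolic segment from $f(v_0)$ to $f(v_m)$ passes within distance $C$ of $0$. Hence

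$$c\le r(v_0)+|f(v_0)-f(v_m)|\le C\sum_{i=0}^mr(v_i).$$

So a constant multiple of $r$ will serve as $\rho$, once we show that $\sum_{V_R}r(v)^2\le C$.

Let $S_v$ be the set of $\zeta\in\mathbb S^2$ for which the radius $[0,\zeta)$ passes within hyperbolic distance $1$ of $f(v)$. Its area is at least $c\,r(v)^2$. For fixed $\zeta$, all $v$ with $\zeta\in S_v$ lie within distance $C$ of one geodesic ray $\gamma$ in $D$. If $\gamma(t_0)$ is a point of $\gamma$ nearest to $o$, then

$$\big|k(o,\gamma(t))-k(o,\gamma(t_0))-|t-t_0|\big|\le C.$$

Thus those $v$ which belong to $V_R$ lie in two quasihyperbolic balls of radius $C$. By (2.2), the sets $S_v$, $v\in V_R$, have bounded overlap. Summing their areas completes the proof. □

## 5. THE PROOFS OF THEOREM 1.5 AND COROLLARY 1.9

Assume that $D\subset\mathbb R^3$ satisfies (1)–(3). We begin with a lower bound for area, in the spirit of Väisälä's wall theorem [27].

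**Lemma 5.1.** *Let $y\in D$. Let $\Omega\subset D$ be a compact region with smooth boundary $\Sigma$, whose interior contains $\overline B(y,d(y)/2)$. Then*

$$\mathcal H^2\big(\Sigma\cap B_\lambda(y,4d(y))\big)\ge c\,d(y)^2.$$

**Proof.** Assume that $y=0$ and $d(y)=1$, and let $b\in\partial D$ satisfy $|b|=1$. Suppose that the area in question is less than a small number $a$.

Mollifying $\lambda_D(0,\cdot)$, we get a smooth function $u$ on $\Sigma$ with $|u-\lambda_D(0,\cdot)|<1/4$ and $|\nabla u|\le1$. By the coarea formula and Sard's theorem, there is a regular value $t\in(2,3)$ such that $\{u=t\}$ consists of finitely many loops whose lengths $l_i$ satisfy $\sum l_i\le a$. By Lemma 4.1, the $i$th loop bounds a singular disk $\Delta_i\subset D$ within inner distance $Cl_i$ of one of its points. For small $a$, these disks miss $B(0,1)$.

Consider the cycles modulo $2$

$$\Sigma_+=\{u\ge t\}+\sum\Delta_i,\qquad\Sigma_-=\{u\le t\}+\sum\Delta_i.$$

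Since $D$ is contractible, $\Sigma_+$ has winding number $0$ about $b$. It misses the segment from $0$ to $b$, so it has winding number $0$ about $0$. But $\Sigma=\Sigma_++\Sigma_-$ has winding number $1$ about $0$. Hence so does $\Sigma_-$, and its radial projection covers $\mathbb S^2$.

The set $\{u\le t\}$ lies in $B_\lambda(0,4)\setminus B(0,1/2)$, so its projection has area at most $4a$. The disks project into caps of total area at most $C\sum l_i^2\le Ca^2$. Thus $4\pi\le4a+Ca^2$, which fails for small $a$. □

**Lemma 5.2.** *Suppose also that $(*)$ holds. Then, for all $x\in D$, $b\ge1$ and $R>0$,*

$$\sum_{v\in V_R\cap B(x,\,b\,d(x))}d(v)^2\le Cb^2d(x)^2.$$

**Proof.** Let $W$ be the finite set over which we sum. For $v\in W$, take $v^*$ and $G_v$ from Lemma 4.2. By (2.1), $d(v^*)\asymp d(v)$, and all the sets $G_v$ lie in $B(x,r)$ with $r=Cb\,d(x)$.

These sets have bounded overlap. Indeed, fix $y\in D$ and a geodesic from $o$ to $y$. If $y\in G_v$, then $v$ is within distance $C$ of a point of this geodesic whose distance from $o$ is within $C$ of $R$. All such $v$ lie in one quasihyperbolic ball of bounded radius, and (2.2) applies.

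By $(*)$, we can cover $\partial D\cap\overline B(x,2r)$ by finitely many balls $B(y_i,r_i)$, centered on $\partial D$, with $\sum r_i^2\le Cr^2$. We take the radii so small that the doubled balls miss

$$K=\bigcup_{v\in W}\overline B(v^*,d(v^*)/2).$$

Let $\chi_0$ and $\chi_i$ be standard smooth cutoff functions, equal to $1$ on $B(x,r)$ and $B(y_i,r_i)$, respectively, and supported in the doubled balls. The restriction to $D$ of $\chi=\chi_0\prod(1-\chi_i)$ has compact support and equals $1$ on $K$. Also $\int|\nabla\chi|\le Cr^2$.

Hence, for some regular value $t\in(0,1)$, the boundary $\Sigma$ of $\{y\in D:\chi(y)\ge t\}$ has area at most $Cr^2$. Lemma 5.1 now gives

$$\sum_{v\in W}d(v)^2\le C\sum_{v\in W}\mathcal H^2(\Sigma\cap G_v)\le C\,\mathcal H^2(\Sigma)\le Cr^2.\qquad\square$$

**5.1. The proof of Theorem 1.5.** By Theorem 1.4, it suffices to derive (4) from (1)–(3) and $(*)$. The constants may now depend on $L$.

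Let $R\ge k(o,x)+2L$, and let $v_0,\dots,v_m$ be an $(x,L)$-chain. Take a geodesic $\gamma$ from $v_0$ to $v_m$ and a point $z\in\gamma$ with $k(z,x)\le L$. Then $d(z)\asymp d(x)$. Since $k(z,v_0)\ge L\ge1$, we have $\ell(\gamma)\ge d(z)/2$.

Join $v_{i-1}$ to $v_i$ by a geodesic $\alpha_i$, and let $\alpha$ be the resulting path. By Theorem C, $\ell(\alpha)\ge d(z)/(2C_0)$ and $\alpha$ meets $B(z,C_0d(z))$. So $\alpha$ has a subpath of length $d(z)/(2C_0)$ inside $B(z,2C_0d(z))$.

If $\alpha_i$ meets this ball, then (2.1) gives $v_i\in B(x,b\,d(x))$, where $b=b(L,\delta)\ge1$. Also $\ell(\alpha_i)\le e^Ld(v_i)$. Therefore

$$\sum_{i:\ v_i\in B(x,\,b\,d(x))}d(v_i)\ge c\,d(x).$$

Put $\rho(v)=d(v)/(c\,d(x))$ for $v\in V_R\cap B(x,b\,d(x))$, and $\rho(v)=0$ otherwise. Its sum along every $(x,L)$-chain is at least $1$, and $\sum\rho^2\le C$ by Lemma 5.2. This proves (4). □

**5.2. The proof of Corollary 1.9.** The conditions are necessary by Theorems B and 1.4. Conversely, an inner uniform domain is Gromov hyperbolic [5, Theorem 3.6], so Theorem 1.5 applies. □

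## REFERENCES

[1] P. Alestalo, Uniform domains of higher order, *Ann. Acad. Sci. Fenn. Ser. A I Math. Diss.* 94 (1994).

[2] O. Attie, A surgery theory for manifolds of bounded geometry, arXiv:math/0312017.

[3] Z. M. Balogh and S. M. Buckley, Geometric characterizations of Gromov hyperbolicity, *Invent. Math.* 153 (2003).

[4] M. Bestvina and G. Mess, The boundary of negatively curved groups, *J. Amer. Math. Soc.* 4 (1991).

[5] M. Bonk, J. Heinonen and P. Koskela, Uniformizing Gromov hyperbolic spaces, *Astérisque* 270 (2001).

[6] M. Bonk and B. Kleiner, Quasisymmetric parametrizations of two-dimensional metric spheres, *Invent. Math.* 150 (2002).

[7] M. Bonk and O. Schramm, Embeddings of Gromov hyperbolic spaces, *Geom. Funct. Anal.* 10 (2000).

[8] G. E. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.

[9] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

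[10] L. Carleson, The extension problem for quasiconformal mappings, in *Contributions to Analysis*, Academic Press, 1974.

[11] T. A. Chapman and S. Ferry, Approximating homotopy equivalences by homeomorphisms, *Amer. J. Math.* 101 (1979).

[12] C. H. Edwards, Open 3-manifolds which are simply connected at infinity, *Proc. Amer. Math. Soc.* 14 (1963).

[13] R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, *Ann. of Math.* 93 (1971).

[14] F. W. Gehring, Extension theorems for quasiconformal mappings in $n$-space, *J. Analyse Math.* 19 (1967).

[15] F. W. Gehring and B. G. Osgood, Uniform domains and the quasi-hyperbolic metric, *J. Analyse Math.* 36 (1979).

[16] F. W. Gehring and J. Väisälä, The coefficients of quasiconformality of domains in space, *Acta Math.* 114 (1965).

[17] C.-Y. Guo, M. Huang and X. Wang, The dimension-free Gehring–Hayman inequality for quasigeodesics, arXiv:2502.02930.

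[18] J. Heinonen, Quasiconformal mappings onto John domains, *Rev. Mat. Iberoamericana* 5 (1989).

[19] J. Heinonen and S. Yang, Strongly uniform domains and periodic quasiconformal maps, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 20 (1995).

[20] M. Huang and X. Wang, Quasihyperbolic geodesics in John domains in $\mathbb R^n$, arXiv preprint, 2011.

[21] W. Jakobsche, Approximating homotopy equivalences of 3-manifolds by homeomorphisms, *Fund. Math.* 130 (1988).

[22] W. J. R. Mitchell, Defining the boundary of a homology manifold, *Proc. Amer. Math. Soc.* 110 (1990).

[23] J. Stallings, The piecewise-linear structure of Euclidean space, *Proc. Cambridge Philos. Soc.* 58 (1962).

[24] P. Tukia and J. Väisälä, Lipschitz and quasiconformal approximation and extension, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 6 (1981), 303–342.

[25] P. Tukia and J. Väisälä, Quasiconformal extension from dimension $n$ to $n+1$, *Ann. of Math.* 115 (1982).

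[26] J. Väisälä, Quasiconformal maps of cylindrical domains, *Acta Math.* 162 (1989).

[27] J. Väisälä, The wall conjecture on domains in Euclidean spaces, *Manuscripta Math.* 93 (1997).
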